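\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\H}{{\mathbb H}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\wh}{\widehat}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\ch}{\operatorname{ch}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor}{Corollary}
\newtheorem*{thmBorel}{Borel's Theorem}
\newtheorem*{thmSoule}{Soul\'e's Theorem}
\newtheorem*{thmVol}{Volume Rigidity Theorem}
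\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Profinite rigidity of cusped hyperbolic manifolds]{$K$-theory and Profinite Rigidity of Cusped Hyperbolic Manifolds of Odd Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper applies an idea of Neumann and Yang \cite{NY}, the splitting of the $K$-theory of a number field under complex conjugation, to a question about finite quotients. We show that the cusped arithmetic hyperbolic manifolds of a given odd dimension are distinguished from one another by the finite quotients of their fundamental groups.

Throughout, $n=2m-1=2k+1$ is odd and at least $5$. A {\em lattice} is a discrete subgroup of $\Isom(\H^n)$ of finite covolume. It is {\em cusped} if it is not cocompact. Two finitely generated groups have the same finite quotients exactly when their profinite completions are isomorphic. A group $\Gamma$ is {\em good} if $\Gamma\to\wh\Gamma$ induces isomorphisms on cohomology with finite coefficients.

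We call a cusped lattice {\em special} if it is good and has a subgroup of finite index in which every geometrically finite subgroup is a virtual retract, that is, a retract of a subgroup of finite index. Every cusped arithmetic lattice is special; $O^+(n,1;\Z)$ is an example. The retractions are provided by \cite[Theorem 1.4]{BHW}. Goodness holds because such a lattice is virtually a retract of the fundamental group of a compact special cube complex (see the introduction of \cite{Za}, and \cite{Ka}). Every virtually compact special cusped lattice is also special, by \cite[\S3]{WZ} and \cite[Theorem 1.3]{CDW}.

\begin{thmA}
Let $\Gamma$ and $\Lambda$ be special cusped lattices in $\Isom(\H^n)$, with $n\ge5$ odd. Then every isomorphism $\wh\Gamma\to\wh\Lambda$ is, up to an inner automorphism of $\wh\Lambda$, induced by an isometry which conjugates $\Gamma$ to $\Lambda$. Moreover $\Out(\Gamma)\to\Out(\wh\Gamma)$ is an isomorphism.
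\end{thmA}

\begin{cor}
For odd $n\ge5$, the finite quotients of a cusped arithmetic lattice determine it up to conjugacy among all arithmetic lattices in $\Isom(\H^n)$.
\end{cor}

Whether lattices of rank one are determined by their finite quotients is a well known question (see \cite{Re}). For complex hyperbolic lattices the answer is no \cite{St}. In real dimension $3$, Bridson, McReynolds, Reid and Spitler \cite{BMRS} found the first lattices that are determined among all finitely generated residually finite groups. Liu \cite{Liu1} showed that only finitely many hyperbolic $3$-manifolds can share their finite quotients. Xu \cite{Xu} recently proved that the lattices in $PSL_2(\C)$ are distinguished from one another, and Hou \cite{Hou} has also treated that case. The general results rest on virtual fibering with surface fibers. For cusped manifolds of higher dimension we know of no earlier rigidity theorem, and in odd dimensions it seems not to have been known that even the volume is determined (compare \cite{KKK}). Our proof uses no fibering. It does not reach even dimensions, and it does not compare a lattice with arbitrary finitely generated groups.

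The closest predecessor in method is Liu's paper \cite{Liu2}. He moves representations between $3$-manifold groups through their completions, as in \cite{BMRS}, and he recovers the volume from the Bloch invariant, assuming that $p$-adic regulators are injective. We use reduction modulo primes instead, which needs no conjecture.

Let $E\subset\C$ be a non-real Galois number field and let $\delta$ be its complex conjugation. Put $\varepsilon=(-1)^{m-1}$, and write $x^\varepsilon=\frac12(x+\varepsilon\delta x)$ for the projection of $K_n(E)\otimes\Q$ onto the $\varepsilon$-eigenspace of $\delta$. This eigenspace carries the volume. For $n=3$ it is the group $\mathcal B_-(E)$ of \cite{NY}. Let $\ell$ be a prime, let $S$ be a finite set of primes containing $\ell$ and the primes that ramify in $E$, and let $\O=\O_E[1/S]$. By a theorem of Soul\'e, $K_n(E)\otimes\Q_\ell$ can be identified with $H^1(\O,\Z_\ell(m))\otimes\Q$.

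\begin{thmB}
Assume that $\ell\equiv1\pmod{2m}$ and that $\ell$ is unramified in $E$. Let $\Xi\subset H^1(\O,\Z_\ell(m))$ be a finite set of classes $\xi$ with $\xi^\varepsilon\ne0$ in $K_n(E)\otimes\Q_\ell$. Then there are infinitely many primes $v$ of $E$, with Frobenius element $\delta$, at which every $\xi\in\Xi$ has nonzero reduction in $H^1(\F_v,\Z_\ell(m))$.
\end{thmB}

The condition on the Frobenius element is what we need. At these primes both the volume of a representation and its reality can be seen. This lets us match the holonomy representations of $\Gamma$ and $\Lambda$ in Section 5. A convergent Eisenstein series, constructed in Section 4, then locates the lattice inside its completion.

\section{Cusps and profinite completions}

Let $W=\Q e_0\oplus\Q^{2k}\oplus\Q e_\infty$. The middle summand carries the Euclidean form and is orthogonal to the null vectors $e_0,e_\infty$, and $\langle e_0,e_\infty\rangle=-1$. Let $G=SO(W)$, with Lie algebra $\g$. Then $G(\R)=G^0\times\{\pm1\}$, where $G^0$ is the group of orientation preserving isometries of $\H^n$. In upper half space coordinates $(x,y)$, with $e_\infty$ representing $\infty$, we use the isometries
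$$u(t)(x,y)=(x+t,y),\qquad d_s(x,y)=(sx,sy),\qquad \iota(x,y)=\frac{2(x,y)}{|x|^2+y^2}.$$
On $W$, the map $u(t)$ fixes $e_\infty$, sends $e_0$ to $e_0+t+\frac12\langle t,t\rangle e_\infty$, and sends a vector $w$ of the middle summand to $w+\langle w,t\rangle e_\infty$. The map $d_s$ multiplies $e_0$ by $s^{-1}$ and $e_\infty$ by $s$, and $\iota$ interchanges $e_0$ and $e_\infty$. The $u(t)$ form a unipotent group $U$. Its normalizer $B$ in $G$ consists of the elements $u(t)d_sR$ with $R\in SO(2k)$. We call $R$ the {\em rotation part}.

Call a special cusped lattice {\em toral} if it is torsion free and lies in $G^0$, its cusp groups are unipotent, and its geometrically finite subgroups are virtual retracts. Every special cusped lattice has a toral subgroup of finite index (take a neat one), and subgroups of finite index in a toral lattice are toral.

Until Section 6, $\Gamma$ and $\Lambda$ are toral, and $M$ and $N$ are their quotient manifolds with the cusps cut off. We write $P=P_1,P_2,\dots$ for cusp groups of $\Gamma$ representing the boundary tori $T_i$ of $M$, and $Q=Q_1,Q_2,\dots$ for those of $\Lambda$. The inclusions into $G^0$ are denoted by $\rho_\Gamma$ and $\rho_\Lambda$. By Garland and Raghunathan \cite{GR}, $H^1(\Gamma;\g)=0$, since $n\ge4$. We may therefore assume that $\Gamma\subset G(\overline\Q)$ and $P\subset U$, and similarly for $\Lambda$.

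\begin{lemma}\label{retract}
Let $P$ be any cusp group of $\Gamma$. Its closure in $\wh\Gamma$ is its profinite completion $\wh P$, and $\Gamma\cap\wh P=P$. If $P'$ and $P''$ are cusp groups other than $P$, then
$$\wh P\cap\wh P'\,\Gamma\,\wh P''=P.$$
\end{lemma}

\begin{proof}
By Klein's combination theorem there are subgroups $P_0'\subset P'$ and $P_0''\subset P''$ of finite index which generate with $P$ a geometrically finite free product. This product is $P*P_0'*P_0''$, unless $P''$ is conjugate to $P'$ by an element of $P$. In that case we take $P_0''$ to be the corresponding conjugate of $P_0'$, and the product is $P*P_0'$. Hence a subgroup $\Gamma'$ of finite index contains these three groups and has a retraction $r:\Gamma'\to P$ that kills $P_0'$ and $P_0''$. Extending $r$ to $\wh{\Gamma'}$ gives the first assertion.

Let $e=b'\gamma b''\in\wh P$, with $b'\in\wh P'$, $\gamma\in\Gamma$, $b''\in\wh P''$. By moving elements of $P'$ and $P''$ into $\gamma$, we may assume that $b'$ and $b''$ lie in the closures of $P_0'$ and $P_0''$. Then $\gamma\in\Gamma\cap\wh{\Gamma'}=\Gamma'$, so $e=r(e)=r(\gamma)\in P$.
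\end{proof}

The {\em profinite cusps} of $\Gamma$ are the points of $\cC_\Gamma=\coprod_i\wh\Gamma/\wh P_i$. For an open subgroup $\Omega\subset\wh\Gamma$, the boundary tori of the corresponding cover $M_\Omega$ are indexed by $\Omega\backslash\cC_\Gamma$. For virtually compact special groups the next two results are essentially known \cite{WZ,Za}. We derive them from goodness.

\begin{lemma}\label{annulus}
For all but finitely many primes $p$, no closed subgroup $Z'\cong\Z_p^{n-2}$ of $\wh\Gamma$ fixes two points of $\cC_\Gamma$.
\end{lemma}

\begin{proof}
For almost all $p$, the inclusion $\rho_\Gamma$ extends continuously to $\wh\Gamma$ over a finite extension of $\Q_p$. We take $\g$ over that field. Suppose $Z'$ fixes $x\ne x'$, and choose an open subgroup $\Omega\supset Z'$ with $\Omega x\ne\Omega x'$. We have
$$H_{n-1}(M_\Omega,\partial M_\Omega;\g)\cong H^1(M_\Omega;\g)=0.$$
Hence $H_{n-2}(\partial M_\Omega;\g)\to H_{n-2}(M_\Omega;\g)$ is injective. By goodness, so is
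$$H_{n-2}(\Omega_x;\g)\oplus H_{n-2}(\Omega_{x'};\g)\to H_{n-2}(\Omega;\g),$$
where $\Omega_x$ and $\Omega_{x'}$ are the stabilizers.

Let $\mathfrak u$ be the Lie algebra of the Zariski closure of the image of $\Omega_x$, and take $0\ne X\in\mathfrak u$. The class $[Z']\otimes X\in H_{n-2}(Z';\g)$ reaches $H_{n-2}(\Omega;\g)$ through either summand. It therefore vanishes in $H_{n-2}(\Omega_x;\g)\cong H^1(\Omega_x;\g)$. There it is represented by a homomorphism $\Omega_x\to\mathfrak u$, which extends to an endomorphism of $\mathfrak u$ of rank one. A coboundary with values in $\mathfrak u$ comes from an element normalizing $\mathfrak u$. As an endomorphism of $\mathfrak u$ it is thus a scalar plus a skew matrix, and in dimension $2k\ge4$ no such matrix has rank one.
\end{proof}

\begin{proposition}\label{cusps}
If $\Gamma$ and $\Lambda$ have the same completion $\Pi$, there is a $\Pi$-equivariant bijection $\cC_\Gamma\to\cC_\Lambda$.
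\end{proposition}

\begin{proof}
Choose $p$ so that Lemma \ref{annulus} holds for both lattices. Let $x\in\cC_\Gamma$, and let $Z\cong\Z_p^{n-1}$ be the Sylow $p$-subgroup of its stabilizer $\Pi_x$. Take the direct limit, over open $\Omega\supset Z$, of the mod $p$ cohomology sequences of the pairs $(M_\Omega,\partial M_\Omega)$. By goodness we obtain an exact sequence
$$H^{n-2}(Z)\to H^{n-2}(Z;\Map(\cC_\Gamma))\to J\to H^{n-1}(Z)\to H^{n-1}(Z;\Map(\cC_\Gamma)),$$
where $\Map$ denotes continuous $\F_p$-valued functions. By Poincar\'e duality, $J$ is the limit of the groups $H_1(\Omega;\F_p)$ under transfer. It depends only on $\Pi$ and $Z$, so there is a second such sequence with $\cC_\Lambda$ and the same $J$.

If $Z$ acts on a profinite space $Y$ with stabilizers of rank less than $q$, then $H^q(Z;\Map(Y))=0$. Indeed this group is the space of sections of a sheaf on $Z\backslash Y$ whose stalks are the groups $H^q(Z_y)$. By Lemma \ref{annulus}, this applies with $q\ge n-2$ to each invariant compact open subset of $\cC_\Gamma-\{x\}$. Now $\Map(\cC_\Gamma)$ is the direct sum of the constants and the functions vanishing at $x$. So the first and last maps of the sequence are isomorphisms, and $J=0$.

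The second sequence now shows that $H^{n-1}(Z;\Map(\cC_\Lambda))\neq0$. Hence an open subgroup of $Z$ fixes a point $y\in\cC_\Lambda$. This point is unique by Lemma \ref{annulus}, so it is fixed by the abelian group $\Pi_x$. In the same way $\Pi_y$ fixes a unique point of $\cC_\Gamma$, which must be $x$. Thus $\Pi_x=\Pi_y$, and $x\mapsto y$ is the required bijection.
\end{proof}

After renumbering the cusps and conjugating $\Lambda$ in $\Pi$, we then have
\begin{equation}\label{normal}
\wh Q_i=h_i\wh P_ih_i^{-1},\qquad h_i\in\Pi,\quad h_1=1 .
\end{equation}

\section{Borel's Theorem and the proof of Theorem B}

For a commutative ring $A$, the group $K_n(A)\otimes\Q$ is the quotient of $H_n(GL(A);\Q)$ by the decomposable classes. We use the following results \cite{Bo,So}.

\begin{thmBorel}
The space $K_n(\O)\otimes\Q=K_n(E)\otimes\Q$ is finite dimensional and is detected by the regulators at the complex places of $E$. The regulator $\reg$ at the given embedding is evaluation of a primitive continuous class $b\in H^n_c(GL(\C);\R)$, and $\reg(\delta x)=\varepsilon\reg(x)$.\qed
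\end{thmBorel}

In particular $\reg(x)=\reg(x^\varepsilon)$. For $n=3$ this is the observation of \cite{NY} that the volume factors through $\mathcal B_-(E)$.

\begin{thmSoule}
The \'etale Chern class is a Galois equivariant isomorphism $K_n(\O)\otimes\Q_\ell\to H^1(\O,\Z_\ell(m))\otimes\Q$.\qed
\end{thmSoule}

We also need this map on homology. Let $A$ be $\O$ or one of its residue fields. The slant product with the $m$-th Newton polynomial in the \'etale Chern classes of the tautological representation is a natural map
$$\ch:H_n(GL(A);\Z)\to H^1(A,\Z_\ell(m)).$$
The Newton polynomial is additive under direct sums. Hence $\ch$ kills decomposable classes, and on $K_n(A)$ it is $\pm m$ times the Chern class.

The next proof is a Kummer theory argument, of the kind used for reduction maps in \cite{BGK}, with a prescribed Frobenius element.

\begin{proof}[Proof of Theorem B]
Let $\mathcal G$ be the Galois group over $\Q$ of the maximal extension unramified outside $S$ and $\infty$. Let $\mathcal G_E$ and $\mathcal N$ be the subgroups fixing $E$ and $E(\mu_{\ell^\infty})$. We represent each $\xi\in\Xi$ by a continuous cocycle $\mathcal G_E\to\Z_\ell(m)$.

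Since $\ell\equiv1\pmod{2m}$, there is $\nu\in\Z_\ell^\times$ with $\nu^m=\varepsilon$. Since $\ell$ is unramified in $E$, there is $\sigma\in\mathcal G$ which restricts to $\delta$ on $E$ and has cyclotomic character $\nu$. It acts on $\Z_\ell(m)$ by $\varepsilon$. For $\tau\in\mathcal N$ we therefore have
$$\xi((\tau\sigma)^2)=\xi(\tau)+\xi(\sigma\tau\sigma^{-1})+\xi(\sigma^2)=2\xi^\varepsilon(\tau)+\xi(\sigma^2).$$
As $H^1(\mathcal G_E/\mathcal N,\Q_\ell(m))=0$, the restriction of $\xi^\varepsilon$ to $\mathcal N$ is a nonzero homomorphism to $\Z_\ell$. So $\xi((\tau\sigma)^2)$ vanishes only for a set of $\tau$ of Haar measure zero. Choose $\tau$ so that it is nonzero for every $\xi\in\Xi$.

By Chebotarev's theorem there are Frobenius elements $\sigma_j\to\tau\sigma$, at primes over distinct rational primes $p_j$, with $\sigma_j|_E=\delta$. Let $v_j$ be the corresponding primes of $E$. Then $H^1(\F_{v_j},\Z_\ell(m))=\Z_\ell/(p_j^{2m}-1)$, and the reduction of $\xi$ is the class of $\xi(\sigma_j^2)$. Now $p_j^{2m}-1$ tends to $\nu^{2m}-1=0$, while $\xi(\sigma_j^2)$ has a nonzero limit. So the reduction is nonzero for all large $j$.
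\end{proof}

\section{Representations and their classes in $K$-theory}

A representation $\rho:\Gamma\to G(\C)$ is {\em horospherical} if each $\rho(P_i)$ is a Zariski dense subgroup of a conjugate $g_iUg_i^{-1}$. We call $(g_i)$ a {\em framing}. The representation is {\em rigid} if $H^1(\Gamma;\g)=0$ for the action through $\rho$.

The conjugacy class of a rigid representation is Zariski open in the representation variety. Hence there are finitely many such classes. Each contains a representation over $\overline\Q$, which can be taken real if the class contains a real representation. Fix a set $\Sigma(\Gamma)$ of such representatives for the rigid horospherical classes, with $\rho_\Gamma\in\Sigma(\Gamma)$. Fix algebraic framings for them, real when the representation is real. After conjugating we may assume $g_1=1$. We take $E$ and $S$ so large that $\sqrt{-1}\in E$, $2\in S$, and all these data are defined over $\O$.

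Goncharov \cite{Go} attached a class in $K_n(\overline\Q)\otimes\Q$ to a hyperbolic $n$-manifold; see also \cite{Ku}. We need a version for all $\rho\in\Sigma(\Gamma)$ which behaves well under reduction.

Let $Y_i$ be the mapping torus of the doubling map of $T_i$, let $X=M\cup\bigcup Y_i$, and put $D=2^{n-1}-1$. Then $H_n(Y_i)=0$, and $D[T_i]$ bounds in $Y_i$. So there is a unique $z\in H_n(X;\Z)$ with image $D[M]$ in $H_n(X,\bigcup Y_i)=H_n(M,\partial M)$. Extend $\rho$ to a representation $\tilde\rho$ of $\pi_1X$ by sending the stable letter of $Y_i$ to $g_id_2g_i^{-1}$. Let $\wedge^m_\pm$ be the two irreducible summands of $\wedge^mW$ over $\Q(\sqrt{-1})$, and let $r:G\to GL_d$ be the representation on $\wedge^m_+$. Define
$$\beta(\rho)\in K_n(E)\otimes\Q,\qquad \xi(\rho)\in H^1(\O,\Z_\ell(m))$$
to be the images of $(r\tilde\rho)_*z$. Under Soul\'e's isomorphism $\xi(\rho)=\pm m\beta(\rho)$, with a fixed sign.

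A real representation acts on $\H^n$ and has a volume $\Vol(\rho)$. It is obtained by pulling back the bounded volume class to $H^n_b(M)\cong H^n_b(M,\partial M)$ and evaluating on $[M]$. We have $\Vol(\rho_\Gamma)=\vol(M)$, and the following holds \cite{BBI}.

\begin{thmVol}
For $\rho:\Gamma\to G^0$ we have $|\Vol(\rho)|\le\vol(M)$. Equality holds only if $\rho$ is conjugate to $\rho_\Gamma$ by an isometry.\qed
\end{thmVol}

\begin{lemma}\label{regvol}
There is a constant $C\ne0$, depending only on $n$, such that $\reg\beta(\rho)=C\Vol(\rho)$ for all real $\rho\in\Sigma(\Gamma)$.
\end{lemma}

\begin{proof}
The groups $\pi_1Y_i$ are amenable, so $H^n_b(X)\cong H^n_b(X,\bigcup Y_i)$. Hence the volume class takes the value $D\Vol(\rho)$ on $\tilde\rho_*z$. This class spans $H^n_c(G(\R);\R)$, so it remains to see that $r^*b\ne0$.

By van Est's theorem, $r^*b$ is computed by the induced map of compact duals $S^n\to U(d)$. This map sends the coset of $g\in SO(2m)$ to $r(g)r(\theta g)^{-1}$, where $\theta$ is conjugation by a reflection. It is the clutching function of the bundle $\wedge^m_+TS^{2m}$. In degree $2m$, the Chern characters of $\wedge^m_+$ and $\wedge^m_-$ differ by $\pm2^m$ times the Euler class, and their sum is a polynomial in the Pontryagin classes. So this bundle has nonzero top Chern character, and $r^*b\neq0$.
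\end{proof}

Now let $v$ be a prime of $\O$, of residue characteristic $p$. The reduction $\rho_v$ maps $P_i$ into the $p$-group $U_i=g_iU(\F_v)g_i^{-1}$. Since $p\ne\ell$, the relative fundamental class gives an element
$$[\rho_v]\in H_n(G(\F_v),\{U_i\};\Z_\ell)=H_n(G(\F_v);\Z_\ell).$$

\begin{lemma}\label{reduction}
The reduction of $\xi(\rho)$ at $v$ is $D\ch(r_*[\rho_v])$.
\end{lemma}

\begin{proof}
In $H_n(X,\partial M)$ we have $z=D[M]+\sum w_i$ with $w_i\in H_n(Y_i,T_i)$. The group $\pi_1Y_i$ maps into the semidirect product $B_i$ of $U_i$ and a finite cyclic group $C_i$, and $H_n(B_i,U_i;\Z_\ell)=H_n(C_i;\Z_\ell)$. The map from $(Y_i,T_i)$ to the classifying space of $C_i$ factors through a pointed circle. Hence $w_i$ has image zero, and $(\tilde\rho_v)_*z=D[\rho_v]$.
\end{proof}

If $\Gamma$ and $\Lambda$ have the same completion $\Pi$, then by goodness and \eqref{normal} both $[M]$ and $[N]$ generate $H_n(\Pi,\{\wh P_i\};\Z_\ell)\cong\Z_\ell$. Thus
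\begin{equation}\label{mu}
[N]=\mu[M]\quad\text{for some }\mu\in\Z_\ell^\times .
\end{equation}

\section{Eisenstein classes and double cosets}

The classes constructed here are instances of Harder's Eisenstein cohomology \cite{Ha}. We choose coefficients for which the series converge and their terms can be computed directly.

Put $a=2m$ and $V=(\wedge^mW_\C)^{\otimes a}$, with its invariant symmetric form. The element $-1$ acts trivially on $V$. Let $\cH=H^k(U;V)$. This can be computed with polynomial cochains, or with $U$-invariant $V$-valued forms on a horosphere. The group $B$ acts on $\cH$ through $B/U$, and the action is defined over $\Q$.

Let $\cH^w$ be the subspace on which $d_s^*=s^w$. It is preserved by $B$. The cup product is a bilinear form $(\ ,\ )$ on $\cH$ with values in $H^{2k}(U;\C)=\C\,dx$. It is preserved by $B$ up to a character, and $(\cH^w,\cH^{w'})=0$ unless $w+w'=2k$.

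Let $\rho$ be a framed horospherical representation and $F$ a finite quotient of $\wh\Gamma$. Filtering $V$ by trivial $U$-modules shows that the framing identifies $H^k(P_i;V)$ with $\cH$, and that twisting by a nontrivial character of $P_i$ kills the cohomology. Hence
$$H^k(\partial M;V\otimes\C[F])=\bigoplus_i\cH\otimes\C[F]^{P_i}.$$
Let $L(\rho,F)$ be the image of $H^k(M;V\otimes\C[F])$ in this space. It is defined over $E$ if $\rho$ and its framing are. By Stokes' theorem it is isotropic for the cup product on $\partial M$. On the $i$-th summand, that product is a nonzero multiple of $(\ ,\ )$ tensored with the standard form on $\C[F]$.

Let $f=f_1\wedge\dots\wedge f_k$, where the $f_j$ span a maximal isotropic subspace of $\C^{2k}$. Such subspaces fall into two families. Put $z_j=\langle f_j,x\rangle$ and
$$\theta_f(x)=u(x)(e_0\wedge f),\qquad \omega_f=\theta_f(x)^{\otimes a}\,dz_1\wedge\dots\wedge dz_k,\qquad \Theta_f=e_\infty\wedge f .$$
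Since $u(f_j)$ fixes $e_0\wedge f$, the function $\theta_f$ depends only on $z_1,\dots,z_k$. So $\omega_f$ is a closed $V$-valued form on $\H^n$. For an isometry $g$, let $g^*$ denote pullback followed by the action of $g^{-1}$ on $V$. Then
$$u(t)^*\omega_f=\omega_f,\qquad d_s^*\omega_f=s^{k+a}\omega_f,\qquad R^*\omega_f=\omega_{R^{-1}f}.$$
For the natural equivariant metric on $V$, the norm of $\omega_f$ is therefore a constant times $y^{k+a}$. For an isometry $g$ not fixing $\infty$, define
$$I_g(f,f')=\int_{y=1}\langle g^*\omega_f\wedge\omega_{f'}\rangle .$$

\begin{lemma}\label{formula}
There is a constant $C'\ne0$ such that
$$I_g(f,f')=\pm C'\,\frac{\langle g\Theta_{f'},\Theta_f\rangle^{a+1}}{|\langle ge_\infty,e_\infty\rangle|^{2a+k+1}},$$
where the sign depends only on the family of $f'$.
\end{lemma}

\begin{proof}
First let $g=\iota$, and suppose that $(f_j)$ and $(f_j')$ are dual bases. Put $z_j'=\langle f_j',x\rangle$, so that $|x|^2=2\sum z_jz_j'$. Put $\Delta=|x|^2+1$, $\zeta_j=2z_j/\Delta$, $\zeta=\sum\zeta_jf_j'$ and $\zeta'=\sum z_j'f_j$. Then
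\begin{align*}
\iota\,\theta_f(2x/\Delta)&=(e_\infty+\zeta)\wedge\textstyle\bigwedge_j(f_j+\zeta_je_0),\\
\theta_{f'}(x)&=(e_0+\zeta')\wedge\textstyle\bigwedge_j(f_j'+z_j'e_\infty).
\end{align*}
Their Gram matrix is block diagonal, with determinant $-(1-\sum\zeta_jz_j')^2=-\Delta^{-2}$. Also $\det(\partial\zeta_j/\partial z_l)=2^k\Delta^{-k-1}$. The wedge of all the $dz_j$ and $dz'_j$ is $\pm\sqrt{-1}^{\,k}dx$, with sign given by the family of $f'$. So the integral is a fixed nonzero constant times $\pm\int\Delta^{-2a-k-1}dx$.

By homogeneity, $I_\iota(f,f')=\pm C'\langle f,f'\rangle^{a+1}$ whenever the two isotropic subspaces are transverse. If they meet in even dimension, this follows by continuity. If they meet in odd dimension, the two isotropic $m$-planes in the integrand meet for every $x$, and both sides vanish.

In general write $g=u(t_1)d_sR\iota u(t_2)$ with $s>0$ and $R\in O(2k)$. Then $I_g(f,f')=s^{k+a}I_\iota(R^{-1}f,f')$. Moreover $\langle ge_\infty,e_\infty\rangle=-s^{-1}$ and $\langle g\Theta_{f'},\Theta_f\rangle=-s^{-1}\langle Rf',f\rangle$. The formula follows.
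\end{proof}

\begin{lemma}\label{eis}
For $\phi\in\C[F]^P$ there is a class $x(f,\phi)\in L(\rho_\Gamma,F)$ which differs from the class $\omega_f\otimes\phi$ of the first summand by an element of $\bigoplus_i\cH^{k-a}\otimes\C[F]^{P_i}$. For $\phi'\in\C[F]^P$, its first component satisfies
$$(x(f,\phi)_1,\omega_{f'}\otimes\phi')=\frac1{\vol(T_1)}\sum_{P\gamma P\ne P}\langle\gamma^{-1}\phi,\phi'\rangle I_\gamma(f,f').$$
The sum converges absolutely, and $\vol(T_1)$ is the Euclidean covolume of $P$.
\end{lemma}

\begin{proof}
Since $k+a>2k$, the series
$$\mathcal E=\sum_{\gamma\in P\backslash\Gamma}\gamma^*\omega_f\otimes\gamma^{-1}\phi$$
converges absolutely and locally uniformly, together with its derivatives. Its sum is a closed $\Gamma$-invariant form. Let $x(f,\phi)$ be its class on $\partial M$.

To find the $i$-th component, pair $g_i^*\mathcal E$ with a vector of $\C[F]^{P_i}$ and average over the translations of $T_i$. This does not change the cohomology class. For $i=1$ the trivial coset gives $\omega_f\otimes\phi$. The group $P_i$ permutes all other cosets freely, so their contribution unfolds to a sum over double cosets of multiples of
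$$\int_{\R^{2k}}u(t)^*(\gamma g_i)^*\omega_f\,dt.$$
Each of these is a multiple of a form $\int u(t)^*\iota^*\omega_{f''}\,dt$. As $\iota d_s=d_s^{-1}\iota$, the operator $d_s^*$ multiplies this form by $s^{2k}s^{-k-a}=s^{k-a}$. This proves the first statement. Pairing the unfolded sum with $\omega_{f'}$ gives the second.
\end{proof}

\begin{proposition}\label{atoms}
Let $\Gamma$ and $\Lambda$ have the same completion $\Pi$ and satisfy \eqref{normal}. Suppose there are $b_i\in B(\C)$ such that $\mathbf b=\bigoplus b_i\otimes h_i$ maps $L(\rho_\Gamma,F)$ onto $L(\rho_\Lambda,F)$ for every finite quotient $F$ of $\Pi$. Then:
\begin{enumerate}
\item $\wh P\,\Gamma\wh P=\wh P\Lambda\wh P$;
\item if $\Lambda=\Gamma$, with the same framing and all $h_i=1$, then $b_1$ acts on $U$ by a scalar.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R$ be the rotation part of $b_1$. Then $b_1\omega_f=\chi\,\omega_{Rf}$ in $\cH$, with $\chi\ne0$ independent of $f$. The class
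$$\mathbf b\,x_\Gamma(f,\phi)-\chi\,x_\Lambda(Rf,\phi)$$
lies in $L(\rho_\Lambda,F)$, and all its components have weight $k-a$. It is orthogonal to $x_\Lambda(Rf',\phi')$ by isotropy. Two classes of weight $k-a$ are always orthogonal, so its first component is orthogonal to $\omega_{Rf'}\otimes\phi'$. Lemma \ref{eis} now gives
$$\sum_{P\gamma P\ne P}\langle\gamma^{-1}\phi,\phi'\rangle I_\gamma(f,f')=\kappa\sum_{Q\lambda Q\ne Q}\langle\lambda^{-1}\phi,\phi'\rangle I_\lambda(Rf,Rf'),$$
where $\kappa\ne0$ does not depend on $F,f,f',\phi,\phi'$.

Let $\overline P$ be the image of $\wh P=\wh Q$ in $F$. Take for $\phi$ and $\phi'$ the characteristic functions of $\overline P$ and of $\overline Pw^{-1}\overline P$. Then $\langle\gamma^{-1}\phi,\phi'\rangle$ equals $|\overline P|$ if $\gamma$ maps into $\overline Pw\overline P$, and is zero otherwise. Letting $F$ and $w$ vary, we obtain an equality of finite complex measures on $\wh P\backslash\Pi/\wh P$:
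\begin{equation}\label{measure}
\sum_{P\gamma P\ne P}I_\gamma(f,f')\,[\gamma]=\kappa\sum_{Q\lambda Q\ne Q}I_\lambda(Rf,Rf')\,[\lambda].
\end{equation}
Here $[\gamma]$ is the unit mass at $\wh P\gamma\wh P$.

The points occurring on the left are distinct. Indeed, if $\gamma'=e\gamma e'$ with $e,e'\in\wh P$ and $\gamma\notin P$, then $e\in\Gamma\cdot\gamma\wh P\gamma^{-1}$. Lemma \ref{retract} gives $e\in P$, and then $e'\in P$. The same holds on the right. By Lemma \ref{formula}, each of these points has nonzero mass for suitable $f,f'$. This proves (1).

In case (2), equation \eqref{measure} and Lemma \ref{formula} give
$$\langle\gamma\Theta_{f'},\Theta_f\rangle^{a+1}=\kappa\langle\gamma\Theta_{Rf'},\Theta_{Rf}\rangle^{a+1}$$
for $\gamma\in\Gamma-P$. Both sides vanish for $\gamma\in P$. Since $\Gamma$ is Zariski dense in the connected group $G$, the two matrix coefficients are proportional on $G$. Given $f$, choose $f'$ in the family for which they are nonzero. The representations $\wedge^m_\pm$ are irreducible, so $\Theta_{Rf}$ is proportional to $\Theta_f$. Thus $R$ preserves every maximal isotropic subspace of $\C^{2k}$, and hence every isotropic line. As $k\ge2$, it is a scalar.
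\end{proof}

\section{Matching the holonomy representations}

Let $\Gamma$ and $\Lambda$ have the same completion $\Pi$ and satisfy \eqref{normal}. Choose $E$ and $S$ to serve both $\Sigma(\Gamma)$ and $\Sigma(\Lambda)$. Choose a prime $\ell\equiv1\pmod{2m}$ unramified in $E$, add it to $S$, and let $\mu$ be as in \eqref{mu}. Write $\rho=\rho_\Gamma$. Apply Theorem B to those classes
\begin{equation}\label{xi}
\xi(\rho')-\mu\,\xi(\rho),\qquad\rho'\in\Sigma(\Lambda),
\end{equation}
whose $\varepsilon$-component is nonzero. We get primes $v_1,v_2,\dots$ of $\O$, lying over distinct rational primes $p_j$.

Extend each $v_j$ to $\overline\Q$, and form the ultraproduct of the residue fields $\overline\F_{p_j}$ along a nonprincipal ultrafilter. ``Most $j$'' will refer to this ultrafilter. The ultraproduct is an algebraically closed field of the cardinality of the continuum, and reduction embeds $\overline\Q$ in it. We identify it with $\C$ over $\overline\Q$. The maps $x\mapsto x^{p_j}$ then define a field automorphism $\varphi$ of $\C$ with $\varphi|_E=\delta$. Each reduction $\rho_{v_j}$ extends continuously to $\Pi$. Together these extensions define an abstract homomorphism $\hat\rho:\Pi\to G(\C)$ extending $\rho$.

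\begin{lemma}\label{transport}
There are $\rho'\in\Sigma(\Lambda)$ and $b_i\in B(\C)$ such that $\rho'=b_1\hat\rho\,b_1^{-1}$ on $\Lambda$, and such that $\bigoplus b_i\otimes h_i$ maps $L(\rho,F)$ onto $L(\rho',F)$ for every $F$.
\end{lemma}

\begin{proof}
The cohomology of a finite complex commutes with ultraproducts of coefficients. Applying goodness at each $v_j$, we obtain isomorphisms
$$H^*(\Gamma;A)\cong H^*(\Lambda;A)\qquad\text{for }A=\g\text{ and }A=V\otimes\C[F],$$
where $\Lambda$ acts on $\g$ and $V$ through $\hat\rho$. In particular $\hat\rho|_\Lambda$ is rigid.

The group $h_i^{-1}Q_ih_i$ is dense in $\wh P_i$, so it maps onto $P_i/p_jP_i$. Its image under $\hat\rho$ therefore spans $g_iUg_i^{-1}$. Thus $\hat\rho|_\Lambda$ is horospherical, and there is $g\in G(\C)$ with $\rho'=g\hat\rho g^{-1}|_\Lambda\in\Sigma(\Lambda)$. If $(g_i')$ is the framing of $\rho'$, then $b_i=g_i'^{-1}g\hat\rho(h_i)g_i$ normalizes $U$, and $b_1=g$.

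The isomorphisms above commute with restriction to the cusp groups, once $\wh P_i$ is identified with $\wh Q_i$ by conjugation by $h_i$. A polynomial cocycle on $U$ with rational coefficients can be reduced modulo almost every $v_j$, and it then pulls back to a cocycle on all of $\wh P_i$. Such cocycles span $\cH$. So the resulting map on the $i$-th boundary summand is $b_i\otimes h_i$.
\end{proof}

\begin{lemma}\label{real}
The representation $\rho'$ is real.
\end{lemma}

\begin{proof}
We first look at the shape of the cusp $Q$. Write $\rho(e)=u(\tau e)$ for $e\in P$ and $\rho'(q)=u(\tau'q)$ for $q\in Q$. Here $\tau$ and $\tau'$ are linear isomorphisms onto $\C^{2k}$, defined over $E$, and $\tau$ is real. Let $\alpha:Q\otimes\C\to P\otimes\C$ be the ultraproduct of the isomorphisms $Q/p_jQ=\wh P/p_j\wh P=P/p_jP$. Let $l$ be the similarity by which $b_1$ acts on $U$. Then
$$\tau'=l\,\tau\alpha,\qquad\varphi(\alpha)=\alpha.$$

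Let $\sigma$ be any automorphism of $\C$ over $E$. The spaces $L(\rho,F)$ and $L(\rho',F)$ are defined over $E$. Hence Lemma \ref{transport} implies that $\bigoplus b_i^{-1}\sigma(b_i)\otimes1$ preserves every $L(\rho,F)$. By Proposition \ref{atoms}(2), $\sigma(l)$ is proportional to $l$. So $l$, and with it $\alpha$, is proportional to a matrix over $E$. Write $\alpha$ as a multiple of a matrix $\alpha_0$ over $E$ having an entry equal to $1$. Then $\delta(\alpha_0)=\varphi(\alpha_0)=\alpha_0$, so $\alpha_0$ is real. Consequently:
\begin{equation}\label{definite}
\langle\tau'q,\tau'q\rangle\ \text{ is a nonzero multiple of a positive definite form on }Q\otimes\R .
\end{equation}

Since $\rho$ is real and $v_j$ has Frobenius element $\delta$, we have $\rho_{v_j}(\Pi)\subset G(\F_{p_j})$. The traces of $\rho'$ on $W$ are thus fixed by $\varphi$. They lie in $E$, so they are real. Also $\rho'$ is irreducible on $W_\C$, because $\rho_{v_j}$ is absolutely irreducible for almost all $j$ and $\Lambda$ is dense in $\Pi$. Hence the real span of $\rho'(\Lambda)$ is a real form of the algebra $\operatorname{End}(W_\C)$.

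For $1\ne q\in Q$, the operator $(\rho'(q)-1)^2$ has rank one and image $\C e_\infty$, by \eqref{definite}. The real form is therefore not quaternionic. So $\rho'$ preserves a real structure $W'\subset W_\C$, for which the line $\C e_\infty$ is real. The invariant bilinear form is unique up to scalars, so after scaling $W'$ we may assume that the form is real on $W'$. The induced real structure on $e_\infty^\perp/\C e_\infty$ is a scalar multiple of $\tau'(Q\otimes\R)$, and the form is definite there by \eqref{definite}. Replacing $W'$ by $\sqrt{-1}\,W'$ if necessary, we find that $W'$ has signature $(n,1)$.

Some complex orthogonal map thus carries $W'$ to $W_\R$. Composing it with a real reflection if necessary, we may take it in $G(\C)$. The class of $\rho'$ therefore contains a real representation, and $\rho'$ is real by the choice of $\Sigma(\Lambda)$.
\end{proof}

\begin{proposition}\label{holonomy}
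The action of $\Lambda$ on $\H^n$ through $\rho'$ is conjugate to $\rho_\Lambda$ by an isometry.
\end{proposition}

\begin{proof}
For most $j$, the representations $\rho'_{v_j}$ and $\rho_{v_j}|_\Lambda$ are conjugate over $\overline\F_{p_j}$. By the Noether--Deuring theorem, their composites with $r$ are conjugate in $GL_d(\F_{v_j})$. It follows from \eqref{mu} that $r_*[\rho'_{v_j}]=\mu\,r_*[\rho_{v_j}]$. By Lemma \ref{reduction}, the class \eqref{xi} belonging to $\rho'$ has zero reduction at $v_j$. By the choice of the $v_j$, its $\varepsilon$-component must vanish. That is,
$$\beta(\rho')^\varepsilon=\mu\,\beta(\rho)^\varepsilon\qquad\text{in }K_n(E)\otimes\Q_\ell .$$

Now $\reg\beta(\rho)^\varepsilon=C\vol(M)\ne0$. The two classes lie in the rational vector space $K_n(E)\otimes\Q$, so $\mu$ is a rational number. We may therefore apply $\reg$, and Lemmas \ref{regvol} and \ref{real} give $\Vol(\rho')=\mu\vol(M)$. By volume rigidity,
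$$|\mu|\vol(M)\le\vol(N).$$

Repeat this section with $\Gamma$ and $\Lambda$ interchanged, keeping $E$ and $\ell$. This replaces $\mu$ by $\mu^{-1}$ and gives $|\mu|^{-1}\vol(N)\le\vol(M)$. Hence $|\Vol(\rho')|=\vol(N)$, and the equality case of volume rigidity applies.
\end{proof}

\section{Profinite rigidity}

\begin{proof}[Proof of Theorem A]
Use the given isomorphism to regard $\Gamma$ and $\Lambda$ as subgroups of one completion $\Pi$. By Mostow--Prasad rigidity, the first assertion amounts to showing that they are conjugate in $\Pi$.

Suppose first that both are toral, and arrange \eqref{normal}. By Proposition \ref{holonomy}, we may change the embedding of $\Lambda$ in $G^0$ by an isometry so that $\rho_\Lambda$ and $\rho'$ differ only by a sign character. This character is trivial on the cusp groups, where both representations are unipotent, and it acts trivially on $V$. So $L(\rho',F)=L(\rho_\Lambda,F)$ for the framing of $\rho'$. Lemma \ref{transport} and Proposition \ref{atoms}(1) now give
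$$\wh P\,\Gamma\wh P=\wh P\Lambda\wh P,\qquad\wh P=\wh Q .$$
Fix $\gamma_1\in\Gamma-P$. After conjugating $\Lambda$ by an element of $\wh P$, which changes neither $Q$ nor these equations, we have $\gamma_1\wh P=\lambda_1\wh P$ for some $\lambda_1\in\Lambda-Q$.

Let $\gamma\in\Gamma-P$, and write $\gamma\in e\lambda\wh P$ with $e\in\wh P$ and $\lambda\in\Lambda-Q$. Since $\gamma_1^{-1}\gamma\in\wh P\Lambda\wh P$, we also have $\lambda_1^{-1}e\lambda\in\wh P\Lambda\wh P$. Thus
$$e\in(\lambda_1\wh Q\lambda_1^{-1})\,\Lambda\,(\lambda\wh Q\lambda^{-1}),$$
and $e\in Q$ by Lemma \ref{retract}. This proves $\Gamma\subset\Lambda\wh P$.

Now write any $\gamma\in\Gamma$ as $\lambda e$, with $\lambda\in\Lambda$ and $e\in\wh P$. From $\gamma\gamma_1\in\Lambda\wh P$ we get $e\in\Lambda\cdot\lambda_1\wh Q\lambda_1^{-1}$. Again $e\in Q$ by Lemma \ref{retract}. Hence $\Gamma\subset\Lambda$. The hypotheses of the last two paragraphs are symmetric, so $\Gamma=\Lambda$.

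Next we show that a toral $\Gamma$ is its own normalizer in $\wh\Gamma$. An element $g$ of the normalizer permutes the cusp groups, which are the maximal noncyclic abelian subgroups. By Lemma \ref{annulus}, the closure of each cusp group fixes exactly one point of $\cC_\Gamma$. It follows that $g\in\Gamma\wh P'$ for every cusp group $P'$. After multiplying $g$ by an element of $\Gamma$, we have $g\in\wh P\cap\Gamma\wh P'$ with $P'\ne P$. So $g\in P$ by Lemma \ref{retract}.

In the general case, choose an open normal subgroup $\Pi_0\subset\Pi$ for which $\Gamma_0=\Gamma\cap\Pi_0$ and $\Lambda_0=\Lambda\cap\Pi_0$ are both toral. After a conjugation, $\Gamma_0=\Lambda_0$. Since $\Pi=\Gamma\Pi_0$, the preceding paragraph shows that the normalizer of $\Gamma_0$ in $\Pi$ is $\Gamma$. For the same reason it is $\Lambda$. Thus $\Gamma=\Lambda$.

Taking $\Lambda=\Gamma$ in what we have proved shows that $\Out(\Gamma)\to\Out(\wh\Gamma)$ is onto. An element of $\wh\Gamma$ which normalizes $\Gamma$ also normalizes $\Gamma_0$, and so lies in $\Gamma$. Hence the map is injective.
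\end{proof}

\begin{proof}[Proof of the Corollary]
By Theorem A it is enough to show that a special cusped lattice $\Gamma$ never has the same completion $\Pi$ as a cocompact lattice $\Lambda$. (For good $\Lambda$ this is noted in \cite{Ka}.) Passing to subgroups of finite index, we may assume that $\Gamma$ is toral and that $\Lambda$ is torsion free and lies in $G^0$. By local rigidity we may also assume $\Lambda\subset G(\O)$.

Let $N=\Lambda\backslash\H^n$. As in Lemma \ref{regvol}, the class of $r_*[N]$ in $K_n(E)\otimes\Q$ has nonzero regulator, and hence nonzero $\varepsilon$-component. By Theorem B, for suitable $\ell$ and $v$ the image of $[N]$ in $H_n(GL_d(\F_v);\Z_\ell)$ is nonzero. But this image comes from $H_n(\Pi;\Z_\ell)$, which by goodness equals $H_n(\Gamma;\Z_\ell)=0$.
\end{proof}

\begin{remark}
The parity of $n$ is used twice. The volume is a regulator only in odd dimensions, and only then does $\partial M$ have a middle degree in which the spaces $L(\rho,F)$ record the double cosets. Section 1 applies to every $n\ge4$, but we do not know whether Theorem A holds for even $n$.
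\end{remark}

\end{document}
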